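# Higher rank symmetric spaces, affine buildings and lattices do not embed in $L^1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We use cycles of apartments to show that irreducible symmetric spaces, locally finite affine buildings and lattices of higher rank admit no quasi-isometric embedding into $L^1$. We determine the compression functions of their maps to $L^1$, and show that balls of radius $R$ have distortion of order $\sqrt{\log R}$. Passing to buildings over valued real closed fields, we also exclude quasi-isometric embeddings of these symmetric spaces and lattices into coarse median spaces of finite rank.

## 1. Introduction

Affine buildings describe symmetric spaces at large scale. Kleiner and Leeb [KL97] proved that the asymptotic cones of a symmetric space of non-compact type are affine $\mathbb R$-buildings. Kramer and Tent [KT04] described these cones algebraically, and Appenzeller [App26] constructed in detail the underlying building $\mathcal B$ of a semisimple group over a valued real closed field. In rank one the cone is a tree, and the symmetric space itself embeds quasi-isometrically in a finite product of trees [BDS07]. This paper shows that nothing similar survives in higher rank.

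Our target is $L^1$. It contains Hilbert space, products of trees with the sum metric, and CAT(0) cube complexes with the combinatorial metric. Property (T) excludes equivariant embeddings into $L^1$, but says nothing about maps that ignore the group. By a *higher rank space* we mean one of the following, scaled so that distinct points have distance at least $1$.

- **(a)** A net in a symmetric space of non-compact type with an irreducible factor of rank at least two.
- **(b)** The vertex set of a thick, locally finite affine building of irreducible type and dimension at least two.
- **(c)** An irreducible lattice, with a word metric, in a connected semisimple Lie group with finite centre, no compact factor, and a simple factor of real rank at least two.

Case (b) includes the exotic buildings, which need not have any automorphisms. Case (c) includes $\operatorname{SL}(n,\mathbb Z)$ for $n\ge3$. We write $c_1(Z)$ for the least bi-Lipschitz distortion of a metric space $Z$ in $L^1$.

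**Theorem 6.1.** *Let $X$ be a higher rank space and $o\in X$.*

1. *Let $\omega\colon[0,\infty)\to[0,\infty)$ be non-decreasing with $\omega(0)=0$. There is a Lipschitz map $f\colon X\to L^1$ with $\|f(x)-f(y)\|_1\ge\omega(d(x,y))$ for all $x,y$ if and only if*
$$\int_1^\infty\frac{\omega(t)^2}{t^3}\,dt<\infty .$$
2. *As $R\to\infty$, we have $c_1(B(o,R))\asymp\sqrt{\log R}$.*

*In particular, $X$ has no quasi-isometric embedding into $L^1$.*

Both bounds are attained by maps into Hilbert space, so for these spaces $L^1$ is no better a target than $L^2$. For non-discrete buildings the obstruction is local.

**Theorem 6.2.** *Let $\mathcal B$ be the space of [App26] for a non-trivial real-valued valuation. If the root system has an irreducible component of rank at least two, then every ball in $\mathcal B$ contains finite subsets of arbitrarily large distortion in $L^1$.*

This reaches targets whose asymptotic cones embed in $L^1$, whether or not the targets themselves do.

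**Theorem 6.4.** *No space of type (a) or (c) embeds quasi-isometrically in a coarse median space of finite rank.*

Such targets include finite products of geodesic hyperbolic spaces, mapping class groups, Teichmüller spaces and hierarchically hyperbolic spaces [Bow13, Bow16, BHS19]. The rank of the target may be arbitrarily large.

### 1.1. Cycles of flats

In $\operatorname{SL}(3,\mathbb R)$, the elementary matrices satisfy $[e_{12},e_{23}]=e_{13}$. Each of them moves the standard flat to a flat that stays close to it along a half-plane. The relation therefore gives five flats, arranged in a cycle, in which neighbours share a half-plane. The five bounding walls have three directions, and the direction belonging to $e_{13}$ occurs only once.

A metric induced from $L^1$ is a superposition of cuts. At most scales, a typical cut meets each flat almost in a half-plane. If its boundary line crosses a wall, the cut continues uniquely into the next flat. To distinguish the two flats that meet along the special wall, a cut must thus be parallel to that wall. But then it crosses the other four walls, and following it the long way round shows that it does not distinguish the two flats after all.

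Proposition 3.3 is a quantitative form of this observation. Section 4 isolates a *cycle condition* on a metric space and derives the main inequality from it.

**Theorem 4.4.** *Suppose that $X$ satisfies the cycle condition. There is a constant $C$, depending only on the data of that condition, with the following property. Let $R\ge C$, let $\omega\ge0$ be non-decreasing, and let $\delta$ be a pseudometric of type $L^1$ on $B(o,R)$ with $\omega(d)\le\delta\le L(1+d)$. Then*
$$\int_1^{R/C}\frac{\omega(t)^2}{t^3}\,dt\le CL^2 .$$

We verify the cycle condition in Section 5, by root groups for symmetric spaces and for $\mathcal B$, and by random galleries at infinity for locally finite buildings. The embedding theorems follow in Section 6. The appendix contains a short proof of the qualitative statement for $\operatorname{SL}(3,\mathbb R)$.

### 1.2. Related work

Haettel [Hae16] proved that irreducible symmetric spaces and thick affine buildings of higher rank carry no coarse median. This excludes quasi-isometries onto coarse median spaces, but not embeddings into them. Fisher and Whyte [FW18] studied quasi-isometric embeddings when source and target have equal rank. To our knowledge, the results above are new even for a product of arbitrarily many trees as target.

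The idea of studying maps to $L^1$ through monotone cuts is due to Cheeger and Kleiner [CK10] and to Lee and Raghavendra [LR10]. Our summation over scales is a form of the coarse differentiation of Eskin, Fisher and Whyte [EFW12]. For Heisenberg groups, Cheeger, Kleiner and Naor [CKN11] made the method quantitative, and Naor and Young [NY18] obtained the sharp order $\sqrt{\log R}$ in dimension at least five. Those theorems do not apply here, since Heisenberg groups do not embed quasi-isometrically in CAT(0) spaces [Pau01].

The upper bounds in Theorem 6.1 are known, see Tessera [Tes11] and Gal [Gal08]. The lower bounds for Hilbert space follow from the presence of trees [Tes11], which is no obstruction in $L^1$. Our contribution is the lower bound in $L^1$, and its source in a cycle of flats.

## 2. Metrics of type $L^1$

### 2.1. Cuts

A subset $E$ of a set $Z$ defines the cut pseudometric $\delta_E(x,y)=|1_E(x)-1_E(y)|$. A pseudometric on $Z$ is *of type $L^1$* if its restriction to each finite subset is a non-negative combination of cut pseudometrics. On a finite set, these are exactly the pseudometrics induced by maps to $L^1$, and they form a closed convex cone [DL97, Chapter 4]. The class is therefore closed under pull-backs, pointwise limits and averages.

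Formally, $c_1(Z)$ is the infimum of all $D$ for which some $\delta$ of type $L^1$ satisfies $d/D\le\delta\le d$. By Tychonoff's theorem, it is the supremum of $c_1(F)$ over finite subsets $F\subseteq Z$.

The letters $c,C$ denote positive constants that may change from line to line.

### 2.2. Upper bounds

A metric space has *finite Nagata dimension* if there are $a,n$ with the following property. For each $s>0$, the space has a cover by sets of diameter at most $as$ such that every set of diameter at most $s$ meets at most $n$ members. Symmetric spaces of non-compact type and Euclidean buildings have this property [LS05, §3]. The lattices in (c) embed quasi-isometrically in their symmetric spaces [LMR00]. Hence every higher rank space has finite Nagata dimension.

**Proposition 2.1.** *The "if" part of Theorem 6.1(1) and the upper bound in Theorem 6.1(2) hold.*

*Proof.* For $k\ge0$, let $\mathcal U_k$ be a cover as above for $s_k=2^k/(a+1)$. Define
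$$F_k(x)=\big(\max\{0,\ s_k/2-d(x,U)\}\big)_{U\in\mathcal U_k}\in\ell^2(\mathcal U_k).$$
At most $n$ coordinates are non-zero, so $F_k$ is $\sqrt{2n}$-Lipschitz. If $d(x,y)\ge2^k$, a member containing $x$ shows that $\|F_k(x)-F_k(y)\|\ge s_k/2$.

Consider $\bigoplus_k t_k(F_k-F_k(o))$. For (1), take $t_k=\omega(2^{k+1})/2^k$, which is square summable, and rescale the map. For (2), take $t_k=1$ if $2^k\le2R$, and $t_k=0$ otherwise. Finally, separable Hilbert space embeds isometrically in $L^1$. ∎

## 3. Almost monotone sets

Let $V$ be a Euclidean space of dimension $r$, let $B_t$ be the open ball of radius $t$ about $0$, and let $|E|$ denote Lebesgue measure. Sets are measurable and are compared up to null sets.

Fix closed half-spaces $H_i$, $i\in\mathbb Z/m$, whose boundaries contain $0$. We call these boundaries *walls*, and assume that
$$\partial H_0\ne\partial H_i\qquad\text{for all }i\ne0. \tag{3.1}$$
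By (3.1), there is $\vartheta>0$ such that each affine hyperplane makes an angle of at least $\vartheta$ with $\partial H_0$, or with all the other walls. Choose $b\ge2$ so large that, for every $i$, each hyperplane that meets $B_2$ and makes an angle of at least $\vartheta$ with $\partial H_i$ also meets
$$Q_i=B_b\cap\operatorname{int}H_i .$$
Put $B=B_{2b+1}$. For $u\colon B\to[0,1]$, writing $z=(x+y)/2$, define
$$N(u)=\int_{B\times B}\Big[u(z)(1-u(x))(1-u(y))+(1-u(z))u(x)u(y)\Big]\,dx\,dy .$$
For $E\subseteq B$, let $N(E)=N(1_E)$ and $S(E)=\int_{B\times B}\delta_E(x,y)\,dx\,dy$. Thus $N(E)$ is the measure of the set of segments whose midpoint is separated by $E$ from both endpoints. We have
$$2N(E)=\int_{B\times B}\big[\delta_E(x,z)+\delta_E(z,y)-\delta_E(x,y)\big]\,dx\,dy,\qquad N(E)\le2^rS(E). \tag{3.2}$$

### 3.1. Half-spaces

We count $\emptyset$ and $B$ among the intersections of $B$ with half-spaces.

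**Lemma 3.1.** *If $N(u)=0$, then $u$ is the indicator function of the intersection of $B$ with a half-space. If $N(E^j)\to0$, then a subsequence of $(E^j)$ converges in measure to such a set.*

*Proof.* Extend $u$ by zero and put $O=\{z:(u*u)(2z)>0\}$. This is an open subset of $B$. Since $N(u)=0$, we have $u=1$ almost everywhere on $O$. The midpoint of any two density points of $\{u>0\}$ lies in $O$, also when the two points coincide. Hence $u=1_O$ almost everywhere, and $O$ is closed under midpoints. Being open, $O$ is convex.

In the same way, $1-u$ is the indicator function of an open convex subset of $B$. Separating the two convex sets by a hyperplane proves the first claim.

For the second, pass to a subsequence with $1_{E^j}\to u$ weakly-$*$ in $L^\infty(B)$. Then $1_{E^j}\otimes1_{E^j}\to u\otimes u$ weakly-$*$ as well. The cubic terms in the integrand of $N$ cancel, leaving
$$u(z)-u(z)u(x)-u(z)u(y)+u(x)u(y).$$
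After a linear change of variables, each term integrates $u$ or $u\otimes u$ against a bounded kernel. So $N(u)=\lim N(E^j)=0$. Weak convergence of indicator functions to an indicator function implies convergence in measure. ∎

### 3.2. Crossing a wall

**Lemma 3.2.** *Let $F$ be a half-space whose boundary meets $B_2$ and makes an angle of at least $\vartheta$ with $\partial H_i$. There are $\theta,C>0$ with the following property. If $E,E'\subseteq B$ agree on $H_i$ and $|E\mathbin\triangle(F\cap B)|\le\theta$, then*
$$|(E\mathbin\triangle E')\cap B_1|^2\le C\big(N(E)+N(E')\big).$$

*Proof.* Write $F=\{\langle\nu,\cdot\rangle>\sigma\}$ with $|\nu|=1$ and $|\sigma|<2$. Let $\varphi(x)=\operatorname{dist}(x,V\setminus Q_i)$. For $p\in\overline{B_1}$, put
$$g_E(p)=\int\varphi(x)\,1_E(2x-p)\,dx=2^{-r}\int\varphi\Big(\frac{y+p}2\Big)1_E(y)\,dy .$$
Only points $y\in B$ contribute. Since $\varphi$ is $1$-Lipschitz, $g_E-g_F$ is $\theta$-Lipschitz.

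The derivative of $g_F$ at $p$ in direction $\nu$ is $-\frac12\int_{\Pi_p}\varphi$, where
$$\Pi_p=\{x:2\langle\nu,x\rangle=\sigma+\langle\nu,p\rangle\}.$$
This hyperplane is parallel to $\partial F$ and meets $B_2$, so it meets $Q_i$. By compactness, the derivative is at most $-2\theta$ on $\overline{B_1}$ if $\theta$ is small enough. Then $g_E$ decreases at rate at least $\theta$ in direction $\nu$. With $a=\int\varphi\,1_E$, it follows that
$$\big|\{p\in B_1:|g_E(p)-a|\le t\}\big|\le C_1t\qquad\text{for all }t>0. \tag{3.3}$$

Let $D=(E\mathbin\triangle E')\cap B_1$, which is disjoint from $H_i$. For $p\in D$ and $x\in Q_i$, the points $x$ and $2x-p$ lie in $H_i\cap B$, where $E$ and $E'$ agree. Suppose that $E$ separates them. For one of the sets $E,E'$, the point $p$ is on the same side as $2x-p$. That set separates the midpoint $x$ from both $p$ and $2x-p$. Therefore
$$\int_D|g_E(p)-a|\,dp\le\|\varphi\|_\infty\int_D\int_{Q_i}\delta_E(x,2x-p)\,dx\,dp\le C\big(N(E)+N(E')\big).$$
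By (3.3), we have $|g_E-a|>|D|/(2C_1)$ on at least half of $D$. So the left side is at least $|D|^2/(4C_1)$. ∎

### 3.3. Crossing a cycle of walls

**Proposition 3.3.** *There is a constant $C$ such that, whenever $E_i\subseteq B$, $i\in\mathbb Z/m$, satisfy $E_i\cap H_i=E_{i+1}\cap H_i$ for all $i$,*
$$|(E_0\mathbin\triangle E_1)\cap B_1|^2\le C\Big(\sum_iN(E_i)\Big)\Big(\sum_iS(E_i)\Big).$$

*Proof.* Suppose not. Then there are families $(E_i^j)_i$ with $\mathfrak m_j^2>j\,\varepsilon_js_j$, where
$$\mathfrak m_j=|(E_0^j\mathbin\triangle E_1^j)\cap B_1|,\qquad\varepsilon_j=\sum_iN(E_i^j),\qquad s_j=\sum_iS(E_i^j).$$
By (3.2), $\varepsilon_j\le2^rs_j$, so $\varepsilon_j\to0$. By Lemma 3.1, we may assume that each $E_i^j$ converges in measure to $F_i\cap B$, where $F_i$ is a half-space. The sets $F_i$ and $F_{i+1}$ agree on $H_i\cap B$.

*Case 1: neither $\partial F_0$ nor $\partial F_1$ meets $B_2$.* The two sets agree on $H_0\cap B_2$. After taking complements if necessary, both are therefore disjoint from $B_2$. Let $i\in\{0,1\}$ and let $j$ be large. For each $p\in E_i^j\cap B_1$, at least half of all $h\in B_1$ satisfy $p+h\notin E_i^j$ and $p-h\notin E_i^j$. Hence $|E_i^j\cap B_1|\le CN(E_i^j)$. This gives $\mathfrak m_j^2\le C\varepsilon_j^2\le C\varepsilon_js_j$, a contradiction.

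*Case 2: the boundary of some $F\in\{F_0,F_1\}$ meets $B_2$.* Then $s_j$ is bounded away from zero. There are two paths between $0$ and $1$ in the cycle $\mathbb Z/m$. One crosses $\partial H_0$, and the other crosses the remaining walls. Along one of them, every wall makes an angle of at least $\vartheta$ with $\partial F$.

Follow this path from the end at which the limit is $F$. At each wall $\partial H_i$, the hyperplane $\partial F$ meets $Q_i$, so the next limit is again $F$. Lemma 3.2 therefore applies at every step when $j$ is large. Adding the steps gives $\mathfrak m_j^2\le C\varepsilon_j\le C\varepsilon_js_j$, again a contradiction. ∎

## 4. Definition of the cycle condition

### 4.1. Cycles of flats

Keep $V$ and the $H_i$ as in Section 3. Fix also a lattice $Y\subset V$, a convex cone $\mathcal D\subseteq V$ with non-empty interior, and $\kappa\ge1$. We refer to all these objects as the *data*.

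Let $(X,d,o)$ be a pointed metric space. By a *flat* we mean a $\kappa$-Lipschitz map $\phi\colon Y\to X$ with $d(\phi(0),o)\le\kappa$. No lower bound on distances is required.

**Definition 4.1.** A *cycle at* $\lambda\in Y$ is a family of flats $(\phi_i)_{i\in\mathbb Z/m}$ such that:

- **(C1)** $d(\phi_i(\lambda+y),\phi_{i+1}(\lambda+y))\le\kappa$ for all $i$ and all $y\in Y\cap H_i$;
- **(C2)** $d(\phi_0(\lambda+y),\phi_1(\lambda+y))\ge\kappa^{-1}\operatorname{dist}(y,H_0)-\kappa$ for all $y\in Y$.

The space $X$ satisfies the *cycle condition* if there is a random flat $\phi$ with the following property.

- **(C3)** For each $\lambda\in Y\cap\mathcal D$, there is a random cycle $(\phi_i)$ at $\lambda$ such that $\mathbb E\,F(\phi_i)\le\kappa\,\mathbb E\,F(\phi)$ for all $i$ and all bounded functions $F\ge0$.

When $X$ is countable, randomness refers to Borel probability measures, and $F$ is Borel. We also allow $\mathbb E$ to be a mean defined on all bounded functions, since only its linearity and positivity are used.

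Extend each flat to $V$ by $\phi(x)=\phi([x])$, where $[x]\in Y$ is the integer part in a fixed basis of $Y$. After enlarging the constants, (C1) and (C2) hold for all $y\in H_i$ and all $y\in V$, respectively.

For the rest of this section, $\delta$ is a pseudometric of type $L^1$ with $\delta\le L(1+d)$, defined on a ball containing all points that occur. Constants depend only on the data. For $x,y\in V$ with midpoint $z$, and for $t\ge1$, put
$$\Delta_\phi(x,y)=\delta(\phi x,\phi z)+\delta(\phi z,\phi y)-\delta(\phi x,\phi y)\ge0,$$
$$D_t(\phi,\lambda)=\int_{B\times B}\Delta_\phi(\lambda+tx,\lambda+ty)\,dx\,dy .$$

### 4.2. One scale

**Lemma 4.2.** *For every cycle $(\phi_i)$ at $\lambda$ and every $t\ge1$,*
$$\Big(\int_{B_1}\delta\big(\phi_0(\lambda+tx),\phi_1(\lambda+tx)\big)\,dx\Big)^2\le CLt\Big(L+\sum_iD_t(\phi_i,\lambda)\Big).$$

*Proof.* For $x\in V$, consider the equivalence relation on $\mathbb Z/m$ generated by $i\sim i+1$ whenever $x\in\lambda+H_i$. Put $\phi_i'(x)=\phi_j(x)$, where $j$ is the least member of the class of $i$ in $\{0,\dots,m-1\}$. Then $\phi_i'=\phi_{i+1}'$ on $\lambda+H_i$, and $\delta(\phi_i'x,\phi_ix)\le CL$ by (C1). It therefore suffices to prove the inequality for the $\phi_i'$.

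These maps take finitely many values on $\lambda+tB$. On the set of values, write $\delta=\sum_Ea_E\delta_E$ with $a_E\ge0$. Each $E$ gives sets
$$E_i=\{x\in B:\phi_i'(\lambda+tx)\in E\}$$
that satisfy the hypothesis of Proposition 3.3. By that proposition and the Cauchy–Schwarz inequality, the left side is at most
$$C\Big(\sum_Ea_E\sum_iN(E_i)\Big)\Big(\sum_Ea_E\sum_iS(E_i)\Big).$$
The first sum equals $\frac12\sum_iD_t(\phi_i',\lambda)$ by (3.2). The second is at most $CLt$, since $\delta\le L(1+d)$. ∎

### 4.3. All scales

We write $\operatorname{avg}$ for normalized sums and integrals.

**Lemma 4.3.** *Let $P\subset V$ be a ball of radius $2^n$, with $n\ge C$. For every flat $\phi$,*
$$\sum_{k=1}^n2^{-k}\operatorname*{avg}_{\lambda\in Y\cap P}D_{2^k}(\phi,\lambda)\le CL .$$

*Proof.* Let $P'$ be the concentric ball of radius $(2b+2)2^n$, and let $1\le t\le2^n$. Each point lies in at most $Ct^r$ of the balls $\lambda+tB$, and $P$ contains at least $c2^{nr}$ lattice points. Since $\Delta_\phi\ge0$, we obtain
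$$\operatorname*{avg}_{\lambda\in Y\cap P}D_t(\phi,\lambda)\le C\int_{2B}\operatorname*{avg}_{x\in P'}\Delta_\phi(x,x+th)\,dh .$$

Put $\psi(h)=\operatorname{avg}_{x\in P'}\delta(\phi(x),\phi(x+h))$. For $h\in2B$, translating $P'$ by $th/2$ changes a proportion of at most $Ct2^{-n}$ of it. The distances involved are at most $CLt$. Hence
$$\operatorname*{avg}_{x\in P'}\Delta_\phi(x,x+th)\le2\psi(th/2)-\psi(th)+CLt^22^{-n}.$$
Divide by $t=2^k$ and sum over $k$. The main terms telescope to $\psi(h)-2^{-n}\psi(2^nh)\le CL$, and the errors also add up to at most $CL$. ∎

**Theorem 4.4.** *Suppose that $X$ satisfies the cycle condition. There is a constant $C$, depending only on the data, with the following property. Let $R\ge C$, let $\omega\ge0$ be non-decreasing, and let $\delta$ be a pseudometric of type $L^1$ on $B(o,R)$ with $\omega(d)\le\delta\le L(1+d)$. Then*
$$\int_1^{R/C}\frac{\omega(t)^2}{t^3}\,dt\le CL^2 .$$

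*Proof.* Let $P\subset\mathcal D$ be a ball of radius $2^n$ whose centre has norm at most $C2^n$. For $\lambda\in P$ and scales up to $2^n$, all points used in Lemmas 4.2 and 4.3 lie within $C2^n$ of $o$. We may therefore take $2^n\ge cR$.

Let $\lambda\in Y\cap P$ and $k_0\le k\le n$, where $k_0$ is a sufficiently large constant. By (C2), for every cycle at $\lambda$ and every $x\in B_1$ with $\operatorname{dist}(x,H_0)\ge\frac12$,
$$\delta\big(\phi_0(\lambda+2^kx),\phi_1(\lambda+2^kx)\big)\ge\omega(c2^k).$$
Apply Lemma 4.2 to the random cycle at $\lambda$, take expectations, and use (C3). This gives
$$\frac{\omega(c2^k)^2}{4^k}\le CL\,2^{-k}\big(L+\mathbb E\,D_{2^k}(\phi,\lambda)\big).$$
The law of $\phi$ does not depend on $\lambda$. We can thus average over $\lambda$, sum over $k$, and apply Lemma 4.3 inside the expectation:
$$\sum_{k=k_0}^n\frac{\omega(c2^k)^2}{4^k}\le CL^2 .$$
Since $\omega$ is non-decreasing, this bounds the integral. ∎

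## 5. Verification of the cycle condition

### 5.1. Symmetric spaces and the building $\mathcal B$

We use the setting of [App26, §4]. Let $G<\operatorname{SL}_n$ be a connected semisimple algebraic group, stable under transposition and defined over a real closed field $\mathbb K\subseteq\mathbb R$. Let $K=G\cap\operatorname{SO}_n$, let $\Sigma$ be the restricted root system, and let $U$ be the unipotent group of the positive roots. Put $U_\gamma=\exp(\mathfrak g_\gamma\oplus\mathfrak g_{2\gamma})$. Up to scaling its factors, every symmetric space of non-compact type has the form $G_{\mathbb R}/K_{\mathbb R}$.

Let $\mathbb F\supseteq\mathbb K$ be real closed, with a non-trivial order compatible valuation $v\colon\mathbb F^\times\to\mathbb R$ and valuation ring $O$. The valuation is trivial on $\mathbb K$. If $g=kak'$ is a Cartan decomposition in $G_{\mathbb F}$, put
$$d(o,g.o)=\sum_{\gamma\in\Sigma}|v(\chi_\gamma(a))|,$$
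where $\chi_\gamma$ is the character of $\gamma$. This defines an invariant pseudometric on $G_{\mathbb F}/K_{\mathbb F}$, whether or not $\Sigma$ is reduced [App26, §4.2]. Its metric quotient is $\mathcal B$.

We treat the two spaces together. For a matrix $g$, let $\operatorname{ht}(g)$ be $\max\log|g_{ij}|$ in the real case, and $\max(-v)(g_{ij})$ over $\mathbb F$. The Cartan decomposition gives, for $g$ in the group,
$$c\operatorname{ht}(g)-C\le d(o,g.o)\le C\operatorname{ht}(g)+C, \tag{5.1}$$
with no additive constants in the case of $\mathcal B$.

In the real case, let $\tau=e$. Over $\mathbb F$, choose any $\tau>1$ with $v(\tau)<0$, and divide $d$ and $\operatorname{ht}$ by $-v(\tau)$. Let $Y$ be the cocharacter lattice of the maximal split torus, let $V=Y\otimes\mathbb R$, and put $a_y=y(\tau)$ for $y\in Y$. Conjugation by $a_y$ multiplies $\mathfrak g_\gamma$ by $\tau^{\gamma(y)}$.

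The next lemma is a quantitative form of the fact that root elements fix half-apartments, compare [App26, §5.3].

**Lemma 5.1.** *Let $w\in(U_\gamma)_{\mathbb K}$. If $\gamma(y)\ge0$, then $d(a_y.o,wa_y.o)\le C$. If $w\ne1$, then $d(a_y.o,wa_y.o)\ge-c\,\gamma(y)-C$ for all $y$. The constants do not depend on $\tau$.*

*Proof.* Write $w=\exp(Z_1+Z_2)$ with $Z_j\in\mathfrak g_{j\gamma}$. Then
$$a_y^{-1}wa_y=\exp\big(\tau^{-\gamma(y)}Z_1+\tau^{-2\gamma(y)}Z_2\big).$$
For $\gamma(y)\ge0$, this has bounded height. For $\gamma(y)<0$ and $w\ne1$, its logarithm has height at least $-\gamma(y)-C$. The logarithm is a polynomial on unipotent matrices, so the element itself has height at least $-c\,\gamma(y)-C$. Now apply (5.1). ∎

**Lemma 5.2.** *Suppose that $\Sigma$ has an irreducible component of rank at least two. There are positive roots $\gamma_0,\dots,\gamma_{m-1}$, with $\gamma_0$ proportional to none of the others, and elements $w_i\in(U_{\gamma_i})_{\mathbb K}$, such that $w_0\ne1$ and $w_0w_1\cdots w_{m-1}=1$.*

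*Proof.* Choose simple roots with $\langle\alpha,\beta\rangle<0$, and non-zero $Z\in\mathfrak g_\alpha$ and $Z'\in\mathfrak g_\beta$ over $\mathbb K$. The vector $Z$ is the raising operator of an $\mathfrak{sl}_2$-triple for which $Z'$ has negative weight. So $[Z,Z']\ne0$, and $u=\exp Z$ and $u'=\exp Z'$ do not commute.

Their commutator lies in $\exp\bigoplus_{i,j\ge1}\mathfrak g_{i\alpha+j\beta}$. This group is the product of the $U_\gamma$ over the indivisible roots $\gamma$ in the open cone spanned by $\alpha$ and $\beta$, each taken once [Bor91, §21]. Factoring the commutator gives a relation in which $\alpha$ and $\beta$ occur twice and every other root occurs once. One of the factors of the second kind is non-trivial. Permute the relation cyclically so that it comes first. ∎

**Proposition 5.3.** *Suppose that $\Sigma$ has an irreducible component of rank at least two. Then every net in $G_{\mathbb R}/K_{\mathbb R}$ satisfies the cycle condition. So does the rescaled space $\mathcal B$, with data independent of $\tau$.*

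*Proof.* Take the relation of Lemma 5.2. Put $H_i=\{\gamma_i\ge0\}$, and let $\mathcal D$ be the closed negative Weyl chamber. Then (3.1) holds. Put $g_0=1$ and $g_i=w_0\cdots w_{i-1}$. For $\lambda\in Y\cap\mathcal D$, let $b_i=a_\lambda g_ia_\lambda^{-1}$. These elements lie in a fixed compact set $\Omega''\subset U_{\mathbb R}$ in the real case, and in $U(O)=U_{\mathbb F}\cap\operatorname{SL}_n(O)$ over $\mathbb F$.

For $u$ in a fixed compact subset of $U_{\mathbb R}$, or in $U(O)$, define
$$\phi_i(y)=u\,b_i\,a_y.o .$$
These are flats, for a suitable $\kappa$, and
$$d(\phi_i(\lambda+y),\phi_{i+1}(\lambda+y))=d(a_y.o,w_ia_y.o).$$
By Lemma 5.1, they form a cycle at $\lambda$. It remains to choose $u$ at random.

In the real case, choose $u$ uniformly, for Haar measure, in a compact neighbourhood $\Omega'$ of the identity in $U_{\mathbb R}$. Let $\phi(y)=u'a_y.o$, with $u'$ uniform in $\Omega'\Omega''$. Since $U_{\mathbb R}$ is unimodular, the law of $ub_i$ is at most a fixed multiple of the law of $u'$. This is (C3). Composing with a Borel nearest point map to the net changes only $\kappa$.

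Over $\mathbb F$, the group $U(O)$ is nilpotent, hence amenable as a discrete group. Choose $u$ according to a right invariant mean. Then each $\phi_i$ has the same law as $\phi(y)=ua_y.o$. ∎

### 5.2. Random apartments

Let $X$ be a thick, locally finite affine building of irreducible type and dimension at least two, with its CAT(0) metric and complete apartment system. Let $V$ be the model apartment, with a special vertex as origin. Let $Y$ be the translation lattice of the affine Weyl group, and let $\mathcal C$ be a closed Weyl chamber at $0$. A *chart* is a type-preserving isometry from $V$ onto an apartment.

We use the following standard facts, see [Park06, §2] for the first and [AB08, Chapters 5 and 11] and [Par00] for the others.

- The number $q_s+1\ge3$ of alcoves on a panel depends only on the type $s$ of the panel.
- Every map from a set of alcoves of $V$ to $X$ that preserves Weyl distances extends to a chart.
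- Two sectors at a special vertex whose germs are opposite lie in a unique apartment.
- If two apartments intersect exactly in a half-apartment, then the two remaining closed halves form an apartment.

A *polytope* is a bounded intersection of half-apartments of $V$ with non-empty interior. A *partial chart* is the restriction of a chart to a polytope.

**Lemma 5.4.** *Let $\Omega\subseteq\Omega'$ be polytopes. All partial charts on $\Omega$ have the same number of extensions to $\Omega'$.*

*Proof.* Let $A\not\subseteq\Omega$ be an alcove of $\Omega'$ that is adjacent to an alcove $A'\subseteq\Omega$ across a panel of type $s$. The wall of this panel separates $A$ from all of $\Omega$. So $A'$ is the projection to this panel of every alcove of $\Omega$.

It follows that sending $A$ to any of the $q_s$ other alcoves on the image panel preserves Weyl distances. Each choice extends uniquely to the smallest polytope containing $\Omega\cup A$. The claim follows by induction. ∎

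Let $\lambda\in Y$, and let $x$ be a vertex of the same type. By Lemma 5.4, there is a probability measure $\mu_{\lambda,x}$ on the charts with $\phi(\lambda)=x$ whose restriction to every polytope containing $\lambda$ is uniform. It is invariant under the finite Weyl group at $\lambda$. Hence the chambers at infinity of the sectors $\phi(\lambda+w\mathcal C)$ all have the same law $\nu_x$.

For a chamber at infinity $e$, let $\bar e$ be the germ at $x$ of the sector from $x$ to $e$. Under $\nu_x$, this germ is uniform among the $M$ alcoves at $x$. The number $M$ does not depend on $x$.

**Lemma 5.5.** *Under $\mu_{\lambda,x}$, the pair of chambers at infinity of $\phi(\lambda+\mathcal C)$ and $\phi(\lambda-\mathcal C)$ has law $\nu_x\otimes\nu_x$, conditioned on the two germs being opposite.*

*Proof.* Let $\eta\in Y$ lie in the interior of $\mathcal C$. Let $\Omega_\pm$ be the smallest polytope containing $\lambda$ and $\lambda\pm\eta$. A partial chart on the smallest polytope containing $\Omega_+\cup\Omega_-$ is determined by its two restrictions. By the third fact above, a pair of restrictions occurs exactly when their germs at $x$ are opposite. So the pair is uniform among such pairs. Now let $\eta$ move away from all walls of $\mathcal C$. ∎

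### 5.3. Locally finite buildings

**Proposition 5.6.** *The vertex set of $X$ satisfies the cycle condition.*

*Proof.* Let $o$ be a vertex of the same type as $0$, and let $\mu=\mu_{0,o}$. Our random flat is the restriction to $Y$ of a chart with law $\mu$. Let $\mathcal D=-\mathcal C$.

Since the type is irreducible of dimension at least two, some wall through $0$ is not a wall of $\mathcal C$. Let $H_0\supset\mathcal C$ be the half-apartment that it bounds. All other $H_i$ will be bounded by walls of $\mathcal C$, so (3.1) will hold. Fix $\lambda\in Y\cap\mathcal D$, and note that $0\in\lambda+\mathcal C$.

*Step 1: two charts that branch.* Let $H_0'$ be the smallest half-apartment containing $H_0$ in its interior. Choose $\phi_0,\phi_1$, each with law $\mu$, equal on $\lambda+H_0'$, and conditionally independent given this common restriction.

Fix an alcove $A$ outside $\lambda+H_0'$ that has a panel, of type $s$ say, in its wall. Given the restriction to any large polytope in $\lambda+H_0'$, the image of $A$ is uniform among $q_s$ alcoves, by the proof of Lemma 5.4. By martingale convergence, the same holds given the whole restriction. Thus $\phi_0(A)\ne\phi_1(A)$ with conditional probability $1-1/q_s\ge\frac12$.

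We condition on this event. The law of the common restriction is unchanged, and the conditional laws of $\phi_0$ and $\phi_1$ at most double. The two apartments now intersect exactly in the image of $\lambda+H_0'$. Hence
$$d(\phi_0(\lambda+y),\phi_1(\lambda+y))=2\operatorname{dist}(y,H_0'),$$
which gives (C2), and (C1) for $i=0$.

*Step 2: charts and chambers at infinity.* Let $x=\phi_0(\lambda)$, and let $c_\infty$ be the chamber at infinity of $\phi_0(\lambda+\mathcal C)$. From now on, all laws are conditional on $(x,c_\infty)$.

Let $e$ be a chamber at infinity with $\bar e$ opposite to $\bar c_\infty$. There is a unique chart $\phi_e$ that agrees with $\phi_0$ on $\lambda+\mathcal C$ and maps $\lambda-\mathcal C$ to the sector from $x$ to $e$. It satisfies $\phi_e(0)=o$.

The measure $\mu$, conditioned on $\phi(\lambda)=x$, is $\mu_{\lambda,x}$ conditioned on $\phi(0)=o$. This last event depends only on $c_\infty$. By Lemma 5.5, the conditional law of $\mu$ given $(x,c_\infty)$ is therefore that of $\phi_e$, where $e$ has law $\nu_x$ conditioned on $\bar e$ being opposite to $\bar c_\infty$. This has two consequences.

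- If a random $e$ has law at most $C\nu_x$, and $\bar e$ is always opposite to $\bar c_\infty$, then $\phi_e$ has unconditional law at most $C\mu$.
- We can write $\phi_i=\phi_{e^i}$ for $i=0,1$, where $e^i$ has law at most $2M\nu_x$.

The germs of $e^0$ and $e^1$ coincide, because $\lambda$ lies in the interior of $\lambda+H_0'$.

*Step 3: closing the cycle.* Fix a reduced word $s_1\cdots s_\ell$ for the longest element of the finite Weyl group. In the link of $x$, each panel of a chamber opposite to $\bar c_\infty$ contains at least two such chambers. So we can choose, as a function of $x$, $\bar c_\infty$ and $\bar e^0$, a gallery
$$\bar e^0=A_0,\ A_1,\ \dots,\ A_\ell$$
of type $s_1\cdots s_\ell$, without repetitions, all of whose chambers are opposite to $\bar c_\infty$. Then $A_\ell$ is opposite to $A_0$. Given all previous choices, choose $e$ with law $\nu_x$ conditioned on $\bar e=A_\ell$.

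For $i=0,1$, the pair $(e^i,e)$ has opposite germs and law at most $2M^2\,\nu_x\otimes\nu_x$. Let $\chi_i$ be the chart with $\chi_i(\lambda)=x$ that sends the two sectors $\lambda\pm\mathcal C$ towards $e^i$ and $e$. By Lemma 5.5, its law is at most $2M^2\mu_{\lambda,x}$.

Let $e^i_j$ be the chamber at infinity of $\chi_i(\lambda+s_1\cdots s_j\mathcal C)$. Its law is at most $2M^2\nu_x$. Its germ is $A_j$, since a gallery of reduced type is determined by its ends. By Step 2, the chart $\phi_{e^i_j}$ is defined and has unconditional law at most $2M^2\mu$.

The sectors from $x$ to $e^i_{j-1}$ and $e^i_j$ share their face of type $s_j$. The corresponding charts therefore agree on $\lambda+\mathcal C$ and on a fixed codimension one face of $\lambda-\mathcal C$. So they agree on the convex hull of these two sets. This hull is $\lambda+H$, where $H$ is a half-space that depends only on $s_j$ and is bounded by a wall of $\mathcal C$. The $2\ell+1$ charts belonging to
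$$e^0,\ e^1,\ e^1_1,\ \dots,\ e^1_\ell=e=e^0_\ell,\ \dots,\ e^0_1$$
thus form a cycle at $\lambda$ that satisfies (C3). ∎

### 5.4. Beyond locally finite buildings

Our cycles exist in every thick affine building of irreducible type and dimension at least two. What we need in addition is a way to average them, provided above by Haar measure, by amenability or by counting. A building with infinite thickness and no automorphisms offers none of these.

**Question 5.7.** Does some thick two-dimensional affine building of irreducible type, necessarily not locally finite, embed quasi-isometrically in $L^1$?

## 6. Lattices and asymptotic cones

### 6.1. Compression and distortion

Let $\Gamma<G$ be a lattice of type (c), and let $Z$ be the symmetric space of $G$. We use two results.

- The orbit map $\Gamma\to\Gamma.o\subset Z$ is a quasi-isometric embedding [LMR00].
- The function $\varrho(z)=d(z,\Gamma.o)$ is integrable on $\Gamma\backslash Z$. Indeed, the volume of the cusps decays exponentially [KM99, §5].

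Let $\mathcal F\subset G$ be a Borel fundamental domain for the left action of $\Gamma$, with Haar measure $1$. For $g$ uniform in $\mathcal F$, the law of $\varrho(g.z)$ does not depend on $z\in Z$, because the measure on $\Gamma\backslash G$ is right invariant.

**Theorem 6.1.** *Let $X$ be a higher rank space. A non-decreasing $\omega$ with $\omega(0)=0$ is a lower bound for the compression of a Lipschitz map $X\to L^1$ if and only if $\int_1^\infty\omega(t)^2t^{-3}\,dt<\infty$. Moreover, $c_1(B(o,R))\asymp\sqrt{\log R}$.*

*Proof.* In view of Proposition 2.1, it suffices to establish the inequality of Theorem 4.4 for $X$. Letting $R\to\infty$ then gives the integral condition. Taking $\omega(t)=t/D$ and $L=1$ gives $D^2\ge c\log R$.

In cases (a) and (b), the inequality holds by Propositions 5.3 and 5.6. In case (c), let $\delta$ be of type $L^1$ on the ball of radius $R$ in $\Gamma$, with $\omega(d)\le\delta\le L(1+d)$. Choose a Borel map $\pi\colon Z\to\Gamma$ such that $\pi(z).o$ is an orbit point nearest to $z$. Choose a bounded Borel set $\mathcal F_0\subseteq\mathcal F$ of measure at least $\frac12$. For $z,z'\in B(o,cR)\subset Z$, define
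$$\delta'(z,z')=\int_{\mathcal F_0}\delta\big(\pi(g.z),\pi(g.z')\big)\,dg .$$
This is defined for small $c$ and large $R$, because $d(o,\pi(g.z).o)\le2d(o,g.z)$. It is a pseudometric of type $L^1$.

The integrand is at most $CL\big(1+d(z,z')+\varrho(g.z)+\varrho(g.z')\big)$. By integrability, $\delta'\le CL(1+d)$.

Next, choose $\varrho_0$ such that $\varrho(g.z)>\varrho_0$ has probability at most $\frac18$. On a subset of $\mathcal F_0$ of measure at least $\frac14$, both $g.z$ and $g.z'$ lie within $\varrho_0$ of the orbit. Hence
$$\delta'(z,z')\ge\tfrac14\,\omega\big(c\,d(z,z')-C\big),$$
where $\omega$ is extended by zero to negative arguments. Apply Theorem 4.4 to $\delta'$ on a net in $Z$, and change variables in the integral. ∎

### 6.2. The building $\mathcal B$

**Theorem 6.2.** *If $\Sigma$ has an irreducible component of rank at least two, then every ball in $\mathcal B$ contains finite subsets of arbitrarily large distortion in $L^1$.*

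*Proof.* By homogeneity, it suffices to consider $B(o,\varepsilon)$. The value group of a real closed field is divisible, so $-v(\tau)$ can be taken arbitrarily small. In the rescaled metric of Section 5.1, the ball has radius $R=\varepsilon/(-v(\tau))$.

The data in Proposition 5.3 do not depend on $\tau$. Theorem 4.4 therefore gives $c_1(B(o,\varepsilon))\ge c\sqrt{\log R}$ for arbitrarily large $R$. So $c_1(B(o,\varepsilon))=\infty$, and this number is the supremum over finite subsets. ∎

### 6.3. Coarse median spaces

**Proposition 6.3.** *If $X$ is of type (a) or (c), then $c_1(X_\infty)=\infty$ for every asymptotic cone $X_\infty$ of $X$.*

*Proof.* Let $\mathbb F$ be the real closed field of germs at $+\infty$ of real semialgebraic functions, with
$$(-v)(f)=\lim_{T\to\infty}\frac{\log|f(T)|}{\log T}.$$
Let $\mathcal B$ be the space over $\mathbb F$ attached to the relevant symmetric space $Z$. Let $F=\{g_1.o,\dots,g_k.o\}\subset\mathcal B$ be finite, with $g_1=1$. Each $g_i$ is the germ of a curve $g_i(T)$ in $G_{\mathbb R}$. By (5.1), for large $T$, the map $g_i.o\mapsto g_i(T).o$ multiplies all distances by factors between $c\log T$ and $C\log T$. Here $c$ and $C$ do not depend on $F$.

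Taking $\log T$ to be the scaling factors of the cone shows that every asymptotic cone of $Z$ contains a copy of $F$, with distortion bounded independently of $F$.

For a lattice, choose $\varrho_0$ such that $\varrho(g.z)>\varrho_0$ has probability less than $1/k$. For each $T$, some $g\in\mathcal F$ then moves all the points $g_i(T).o$ to within $\varrho_0$ of $\Gamma.o$. After a translation by $\Gamma$, the first of them lies within $\varrho_0$ of $o$. So the cones of $\Gamma$ also contain uniformly bi-Lipschitz copies of $F$. Theorem 6.2 finishes the proof. ∎

**Theorem 6.4.** *No space of type (a) or (c) embeds quasi-isometrically in a coarse median space of finite rank.*

*Proof.* Such an embedding would induce a bi-Lipschitz embedding of asymptotic cones. An asymptotic cone of a coarse median space of finite rank is bi-Lipschitz equivalent to a median metric space [Bow18, §6]. Median metrics are of type $L^1$ [CDH10]. This contradicts Proposition 6.3. ∎

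**Corollary 6.5.** *For a symmetric space $Z$ of non-compact type, the following are equivalent.*

1. *All irreducible factors of $Z$ have rank one.*
2. *$Z$ embeds quasi-isometrically in a finite product of trees.*
3. *$Z$ embeds quasi-isometrically in $L^1$.*
4. *$Z$ embeds quasi-isometrically in a coarse median space of finite rank.*

*Proof.* The implication from (1) to (2) is [BDS07], applied to each factor. Clearly (2) implies (3) and (4). Each of these implies (1), by Theorems 6.1 and 6.4. ∎

## 7. Appendix: The symmetric space of $\operatorname{SL}(3,\mathbb R)$

Without estimates, the argument is much shorter. We show that $Z=\operatorname{SL}(3,\mathbb R)/\operatorname{SO}(3)$ does not embed quasi-isometrically in $L^1$, using only the first claim of Lemma 3.1.

Let $u=I+E_{12}$, $u'=I+E_{23}$ and $z=I+E_{13}$. The elements
$$(w_0,\dots,w_4)=(z,\ u',\ u,\ u'^{-1},\ u^{-1})$$
have product $1$. Let $V$ be the plane of traceless diagonal matrices, and put $\phi_i(x)=w_0\cdots w_{i-1}e^x.o$. The flats $\phi_i$ and $\phi_{i+1}$ stay at bounded distance on a half-plane $H_i$. Here $H_0=\{x_1\ge x_3\}$, and each other $H_i$ is $\{x_1\ge x_2\}$ or $\{x_2\ge x_3\}$.

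Suppose that $\delta$ is of type $L^1$ on $Z$, with $d/D-D\le\delta\le Dd+D$. Averaging with an invariant mean, we may assume that $\delta$ is invariant under the solvable group of upper triangular matrices. Then $\delta(\phi_i(x),\phi_i(y))=\psi(y-x)$ for a subadditive function $\psi$, and $\psi(tx)/t$ converges to a seminorm as $t\to\infty$. Along an ultrafilter on $t\to\infty$, put
$$\delta_\infty\big((i,x),(j,y)\big)=\lim\ \delta\big(\phi_i(tx),\phi_j(ty)\big)/t .$$

This pseudometric on $\mathbb Z/5\times V$ is Lipschitz and of type $L^1$. By [BDK66], it is induced by a continuous map to an $L^1$ space. Taking superlevel sets writes it as an integral of cuts, each given by five measurable sets $E_i\subseteq V$.

On each plane, $\delta_\infty$ is additive along segments. By (3.2) and Lemma 3.1, for almost every cut, each $E_i$ is a half-plane, empty, or all of $V$. Moreover, $E_i$ and $E_{i+1}$ agree on $H_i$.

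If $E_0\ne E_1$, one of these two sets is bounded by a line parallel to $\partial H_0$. This line crosses the other four walls, and going round the cycle gives $E_0=E_1$, a contradiction. Hence $\delta_\infty((0,x),(1,x))=0$ for almost every $x$. But by Lemma 5.1, this number is at least $c\operatorname{dist}(x,H_0)$. So no such $\delta$ exists.
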